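\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\thm}[1]{Theorem~\ref{#1}}
\newcommand{\lem}[1]{Lemma~\ref{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\Db}{\overline{D}}
\newcommand{\Mane}{Ma\~{n}\'{e}}
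\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[\Mane\ points and stable flows]{\Mane\ points and linearly stable
flows of an ideal fluid in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rigid motions are shown not to be the only steady solutions of the
three-dimensional Euler equation whose linearized evolution is bounded in
the energy norm. Such a stable flow exists in every domain that has
$N$-fold rotational symmetry, $N\geq5$, and is close to a body of
revolution. Stability is deduced from the absence of sign-alternating
\Mane\ points for a finite-dimensional cocycle. The criterion gives the
exact stability threshold for an explicit family of vortices, and a
polynomial lower bound on the lifespan of nearby solutions.
\end{abstract}

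\maketitle

\section{Introduction}

Arnold's variational method supplies many stable steady flows of an ideal
fluid in the plane (see \cite{AK}). In space his quadratic form is
indefinite for every rotational flow, as shown by Rouchon \cite{Ro} and by
Sadun and Vishik \cite{SV}, while the shortwave method of Friedlander and
Vishik \cite{FV} and Lifschitz and Hameiri \cite{LH} has detected growth
in one family of flows after another (a recent instance is \cite{Dai}).
This supports the long-standing expectation that all steady
three-dimensional flows other than rigid motions are unstable; see the
discussions in \cite{FS,FY,Yu}. In its basic linear form the problem is to
decide whether there is a non-rigid steady flow for which every solution
of the linearized equation has bounded energy. To our knowledge no such
flow has been found. The closest results are those of Gallay and Smets
\cite{GS1,GS2}, who exclude exponential growth for a class of vortex
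columns. In this note we show that such flows exist, and in a large class
of domains. In Shvydkoy's paper \cite{Sh}, \Mane\
sequences of a cocycle are used to produce spectrum of the Euler equation.
Here we keep one point out of the spectrum, and this turns
out to be enough for stability.

\section{Statements of the results}\label{S:state}

Let $D$ be a bounded connected domain with $C^\infty$ boundary in $\R^3$
or in $\R^2\times(\R/L\Z)$, and let $n$ be its outer normal. A
\emph{steady flow} is a field $u\in C^2(\Db)$ such that
$$
(u\cdot\n)u=-\n p,\qquad \dv u=0,\qquad u\cdot n|_{\p D}=0 .
$$
We write $\p u$ for its Jacobi matrix and $\chi_t$ for its integral flow.
Let $X$ be the orthogonal complement of the gradients in $L^2(D;\R^3)$,
and $\bP$ the orthogonal projection onto $X$. The linearized equation
\begin{equation}\label{LE}
v_t+(u\cdot\n)v+\p u\,v+\n q=0,\qquad v(t)\in X,
\end{equation}
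generates a $C_0$-group $\bG_t$ on $X$. We call $u$ \emph{linearly stable}
if $\sup_{t\geq0}\|\bG_t\|<\infty$. No symmetry or other constraint is
imposed on the perturbations. If $u$ is \emph{rigid}, i.e.\ $\p u$ is
skew-symmetric, then $\bG_t$ is unitary.

Let $e=(0,0,1)$, and let $R_\theta$ be the rotation through $\theta$ about
the axis $\R e$. Consider a bounded smooth connected domain
$D_0\subset\R^3$ invariant under all $R_\theta$, for example a ball or a
solid torus. We write $D_0=\{f_0<0\}$, where $f_0$ is smooth, rotation
invariant, positive off $\Db_0$, constant near infinity, and $\n f_0=n$ on
$\p D_0$. Our main result is the following.

\begin{theorem}\label{T:main}
Let $N\geq5$ and $k\geq2$ be integers. There is $\varepsilon>0$ such that,
for every smooth $f$ with $f\circ R_{2\pi/N}=f$ and
$\|f-f_0\|_{C^{k+5}}<\varepsilon$, the domain $D=\{f<0\}$ carries a
nonzero steady flow $u\in C^k(\Db)$ with
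$$
\sup_{t\in\R}\|\bG_t\|<\infty .
$$
If $D$ is not a body of revolution, then $u$ is not rigid.
\end{theorem}

There are also explicit real-analytic examples. Identify $\R^2$ with $\C$,
fix $0<\kappa<1$, and put
\begin{equation}\label{hypo}
\Phi(w)=w+\frac{\kappa}{N-1}\,\bar w^{N-1},\qquad
u(\Phi(w))=i\,(w-\kappa\bar w^{N-1}),\qquad |w|\leq1 .
\end{equation}
We regard $u$ as a horizontal field in the cylinder
$D=\Phi(\{|w|<1\})\times(\R/L\Z)$, with $L$ arbitrary. Its streamlines are
hypotrochoids. These flows belong to the family found by Abrashkin and
Yakubovich \cite{AY}.

\begin{theorem}\label{T:hypo}
Let $N\geq4$ and $\kappa_N=\dfrac{N-4}{3N-4}$. The field \eqref{hypo} is a
non-rigid steady flow, and
\begin{itemize}
\item[(i)] if $\kappa<\kappa_N$, then $\sup_{t\in\R}\|\bG_t\|<\infty$;
\item[(ii)] if $\kappa>\kappa_N$, then $\|\bG_t\|\geq e^{\lambda t}$ for
$t\geq0$, where
$$
\lambda=\frac{3N-4}{2}\Big(\frac{\kappa^2-\kappa_N^2}{1-\kappa^2}\Big)^{1/2}.
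$$
\end{itemize}
\end{theorem}

The new assertion here is (i). Part (ii) is a shortwave computation,
included to show that (i) is sharp. Shortwave stability of the
Abrashkin--Yakubovich vortices was studied by Guimbard and Leblanc
\cite{GL}, and the limit $\kappa_N\to1/3$ is Leblanc's threshold for
Gerstner's wave \cite{Le}. Le Diz\`es and Eloy \cite{LDE} found that a
weak $N$-polar strain makes short waves on a vortex resonate only when
$N\leq4$. Such computations bound $\|\bG_t\|$ from below. They do not
exclude unstable eigenvalues or subexponential growth.

Let us recall the lower bound in question. Denote by $\bB_t(x,\xi_0)$ the
cocycle $b(0)\mapsto b(t)$ generated along $\chi_t(x)$ by the system
\begin{equation}\label{BAS}
\xi'=-\p u^{\top}\xi,\qquad
b'=-\p u\,b+2\,(\p u\,b\cdot\xi)\,\xi|\xi|^{-2},\qquad b\perp\xi .
\end{equation}
If $u$ is smooth, then by \cite{FV,LH}
\begin{equation}\label{WKB}
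\|\bG_t\|\geq\|\bB_t(x,\xi_0)\|\qquad\text{for all } x\in D,\ \xi_0\neq0 .
\end{equation}
A known consequence, rederived in Section~\ref{S:nec}, is
\begin{equation}\label{stretch}
\|\p\chi_t\|_{L^\infty}\leq\|\bG_t\|^2 .
\end{equation}
So any shear between neighboring streamlines, as in a non-rigid vortex
column, rules out linear stability. This can be taken further.

\begin{theorem}\label{T:nec}
Suppose that some component of $\p D$ is not a torus. If a smooth steady
flow in $D$ is linearly stable, then $\chi_T$ is the identity for some
$T>0$.
\end{theorem}

We are thus led to flows with the following property:
\begin{equation}\label{iso}
\text{for some $T>0$ the map $\chi_T$ is a Euclidean motion.}
\end{equation}
Let $R=\p\chi_T$ be the linear part of this motion, and let
$\theta\in[0,\pi]$ be its angle of rotation. Dropping the pressure term
from the amplitude equation, we obtain a cocycle $\bA_t(x)$ on
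$\Db\times\R^3$ over the flow $\chi$, generated by
\begin{equation}\label{A}
v'=-\p u(\chi_t(x))\,v .
\end{equation}
Since $\chi_T$ preserves $u$, we have $\bA_T(\chi_T(x))=R\bA_T(x)R^{-1}$,
and so
\begin{equation}\label{iter}
\bA_{jT}(x)=R^j\big(R^{-1}\bA_T(x)\big)^j,\qquad j\in\Z .
\end{equation}

\begin{definition}
A point $x\in\Db$ is called an \emph{alternating \Mane\ point} if
$\bA_T(x)v=-Rv$ for some $v\neq0$.
\end{definition}

By \eqref{iter}, the orbit of such a vector is bounded on the whole line.
So $x$ is a \Mane\ point of $\bA$ in the sense of \cite{Sh}. Our criterion
involves these points and the following inequality of symmetric matrices:
\begin{equation}\label{press}
\n^2p<\Big(\frac{\pi-\theta}{T}\Big)^2 I .
\end{equation}

\begin{theorem}\label{T:crit}
Let a steady flow satisfy \eqref{iso}. Suppose that
\begin{itemize}
\item[(a)] there are no alternating \Mane\ points in $\Db$;
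\item[(b)] inequality \eqref{press} holds along at least one trajectory.
\end{itemize}
Then $\sup_{t\in\R}\|\bG_t\|<\infty$. Both conditions are fulfilled if
\eqref{press} holds throughout $\Db$.
\end{theorem}

As in \cite{Sh}, the failure of a uniform estimate is traced to
approximate solutions along individual trajectories, and then, by
compactness, to a \Mane\ point. The adjoint cocycle of \cite{Sh} needs no
separate treatment, because the relevant operator is self-adjoint. The
resulting estimate keeps $-1$ out of the spectrum of the period map, whose
Cayley transform then yields a positive definite conserved form. This last
step adapts the theory of the central stability zone of Lyapunov and Krein
(see \cite{DK}) to a degenerate Poisson structure. The comparison of
$\n^2p$ with a Poincar\'e constant in time is borrowed from Brenier
\cite{Br}. With fixed endpoints it also appears in the recent blowup
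constructions \cite{ABC,Zh}.

For symmetric planar vortices the criterion leaves only a borderline case
undecided.

\begin{corollary}\label{C:planar}
Let $D=D'\times(\R/L\Z)$ with $D'$ simply connected, and let $u$ be a
smooth planar steady flow. Suppose that $D'$ and $u$ are invariant under
$R_{2\pi/N}$, $N\geq5$, and that the only zero of $u$ in $\overline{D'}$
is the origin, where the vorticity is normalized to be $2$. If the period
of the streamlines is not constant, then $u$ is not linearly stable. If it
is constant, let $\Delta(x)$ be the trace of the horizontal block of
$R_{2\pi/N}^{-1}\bA_{2\pi/N}(x)$. Then $u$ is linearly stable if
$\min\Delta>-2$, and $\|\bG_t\|$ grows exponentially if $\min\Delta<-2$.
\end{corollary}

Planar flows with constant period are the exceptional case in Koch's
instability theorem \cite{Ko}, and they are discussed further in
\cite{DE}. Non-axisymmetric steady flows with closed streamlines were
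constructed by Lortz \cite{Lo} in mirror symmetric solid tori, by a
different method.

We do not claim nonlinear Lyapunov stability. However, the linear theory
does have a nonlinear consequence. For a general steady flow, energy
estimates control a perturbation of size $\delta$ for a time of order
$\log(1/\delta)$. For our flows this time is polynomial.

\begin{theorem}\label{T:life}
Let $s\geq3$ be an integer, and let $u\in C^{s+3}(\Db)$ satisfy the
hypotheses of \thm{T:crit}. There are $\gamma,\delta_0>0$ with the
following property. If $U_0\in X$ and
$\|U_0-u\|_{H^s}\leq\delta\leq\delta_0$, then the solution $U$ of the
Euler equation with $U(0)=U_0$ exists in $H^s$ for
$0\leq t\leq\delta^{-\gamma}$, and $\|U(t)-u\|_{H^s}\leq\delta^{1/2}$ on
this interval.
\end{theorem}

Finally, we remark that walls are needed for our examples. On the flat
torus $v=c-t(c\cdot\n)u$ solves \eqref{LE} for every constant vector $c$,
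so only constant flows are linearly stable there.

\section{A criterion for stability}\label{S:crit}

In this section we prove \thm{T:crit}. We begin with an abstract lemma,
which will be applied to $X$ here and to two-dimensional spaces in
Section~\ref{S:life}. For a function $b$ on $[0,T]$ let
$$
\bK b(t)=\frac12\int_0^tb(\tau)\,d\tau-\frac12\int_t^Tb(\tau)\,d\tau .
$$
This is the primitive of $b$ that takes opposite values at $0$ and $T$.
The operator $\bK$ is skew-adjoint on $L^2(0,T)$.

\begin{lemma}\label{L:zone}
Let $Z$ be a real Hilbert space and $\bJ$ a bounded skew-adjoint operator
on $Z$. Let $\bH(t)$ be a norm continuous $T$-periodic family of bounded,
self-adjoint, uniformly positive operators. Suppose that the self-adjoint
operator $\bQ=\bH+\bJ\bK$ on $L^2(0,T;Z)$ satisfies $\bQ\geq m>0$. Then
every solution of
\begin{equation}\label{can}
(\bH b)'+\bJ b=0
\end{equation}
obeys $\|b(t)\|\leq C\|b(t')\|$ for all $t,t'\in\R$. The constant depends
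only on $m$, $T$, and the bounds on $\bJ$, $\bH$, $\bH^{-1}$.
\end{lemma}

\begin{proof}
In terms of $a=\bH b$ the equation reads $a'=-\bJ\bH^{-1}a$. Its
coefficient is bounded and periodic, so it suffices to bound all integer
powers of the period map $\bM:a(0)\mapsto a(T)$.

Let us regard $c\in Z$ as a constant function on $[0,T]$, and put
$$
\bS c=\frac12\int_0^T(\bQ^{-1}c)(t)\,dt .
$$
Then $\langle\bS c,\tilde c\rangle
=\frac12\langle\bQ^{-1}c,\tilde c\rangle_{L^2(0,T;Z)}$. Hence $\bS$ is
self-adjoint, and
\begin{equation}\label{Sbound}
\frac{T}{2\|\bQ\|}\|c\|^2\leq\langle\bS c,c\rangle\leq\frac{T}{2m}\|c\|^2 .
\end{equation}
For $b=\bQ^{-1}c$ we have $a=\bH b=c-\bJ\bK b$. So $b$ solves
\eqref{can} on $[0,T]$. Since $\bK b(T)=-\bK b(0)=\bS c$, we obtain
$$
a(0)=(\bI+\bJ\bS)c,\qquad a(T)=(\bI-\bJ\bS)c .
$$
The operator $\bJ\bS$ is skew-adjoint for the equivalent inner product
$\langle\bS\,\cdot,\cdot\rangle$. Therefore $\bI\pm\bJ\bS$ are invertible,
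and
$$
\bM=(\bI-\bJ\bS)(\bI+\bJ\bS)^{-1}
$$
preserves this inner product. By \eqref{Sbound},
$\|\bM^j\|^2\leq\|\bQ\|/m$ for all $j\in\Z$.
\end{proof}

We now bring \eqref{LE} to the form \eqref{can} by passing to Lagrangian
coordinates, as in \cite{EMP}. Let $F(t,x)=\p\chi_t(x)$. Differentiating
$\chi_t'=u(\chi_t)$ and $\chi_t''=-\n p(\chi_t)$ in $x$, we get
\begin{equation}\label{F}
F'=\p u(\chi_t)F,\qquad F''=-\n^2p(\chi_t)F .
\end{equation}
Put
$$
g=F^\top F,\qquad \Omega=F^\top F'-(F')^{\top}F .
$$
By \eqref{F}, the skew-symmetric matrix $\Omega$ is independent of $t$.
Under \eqref{iso} we have $F(t+T)=RF(t)$. So $g$ is $T$-periodic, and
$g(0)=g(T)=I$. If $v=Fb$ along a trajectory, then
\begin{equation}\label{pull}
F^\top(v'+\p u\,v)=gb'+2F^\top F'b=(gb)'+\Omega b .
\end{equation}

The map $v\mapsto b=F^{-1}(v\circ\chi_t)$ preserves $X$, because $\chi_t$
is a volume preserving diffeomorphism of $\Db$. Also,
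$F^\top(\n q\circ\chi_t)=\n(q\circ\chi_t)$. Thus \eqref{LE} is equivalent
to
\begin{equation}\label{lagr}
(gb)'+\Omega b+\n\tilde q=0,\qquad b(t)\in X .
\end{equation}
This is \eqref{can} with $Z=X$, $\bH=\bP g$ and $\bJ=\bP\Omega$. By the
periodicity of $g$, the $L^2$ norms of $v(t)$ and $b(t)$ are comparable
uniformly in $t$.

For $x\in\Db$ let us consider the self-adjoint operator
$$
\bQ_x=g(\cdot,x)+\Omega(x)\bK\quad\text{on }L^2(0,T;\R^3),
$$
and let $m(x)$ be the bottom of its spectrum.

\begin{lemma}\label{L:point}
Assume \eqref{iso}. Then
\begin{itemize}
\item[(i)] $m(x)$ is continuous in $x$, and it is an eigenvalue of $\bQ_x$
whenever $m(x)\leq0$;
\item[(ii)] $\Ker\bQ_x\neq\{0\}$ if and only if $x$ is an alternating
\Mane\ point;
\item[(iii)] if \eqref{press} holds along the trajectory of $x$, then
$m(x)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $x\mapsto\bQ_x$ is norm continuous, and so $m$ is continuous.
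Choose unit vectors $b_j$ with $(\bQ_x-m(x))b_j\to0$. The operator $\bK$
is compact on $L^2(0,T;\R^3)$, and $g-m(x)$ is invertible if $m(x)\leq0$.
In that case a subsequence of $b_j$ converges to an eigenvector. This
proves (i).

By \eqref{pull}, the function $v=Fb$ solves \eqref{A} if and only if
$\bQ_xb$ is constant in $t$. Averaging the values at $0$ and $T$, we see
that this constant is $\frac12(b(0)+b(T))$. It vanishes exactly when
$v(T)=-Rv(0)$. This proves (ii).

To prove (iii), take $b\neq0$ and put $y=\bK b$, $\zeta=Fy$. Using
\eqref{F}, we compute
\begin{align*}
|\zeta'|^2-\n^2p\,\zeta\cdot\zeta
&=|Fy'|^2+2F'y\cdot Fy'+|F'y|^2+F''y\cdot Fy\\
&=gy'\cdot y'+\Omega y\cdot y'+\tfrac12(g'y\cdot y)' .
\end{align*}
The last term integrates to zero, since $g'$ is periodic and
$y(T)=-y(0)$. Hence
\begin{equation}\label{index}
\langle\bQ_xb,b\rangle
=\int_0^T\big(|\zeta'|^2-\n^2p(\chi_t(x))\,\zeta\cdot\zeta\big)\,dt .
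\end{equation}
We have $\zeta(T)=-R\zeta(0)$. In a unitary eigenbasis of $R$, each
component of $\zeta$ satisfies $\zeta_l(T)=e^{i\beta}\zeta_l(0)$ with
$\beta\in\{\pi,\pi\pm\theta\}$. Let us expand it in the orthogonal system
$e^{i(\beta+2\pi j)t/T}$, $j\in\Z$. Since $|\beta+2\pi j|\geq\pi-\theta$,
we find
$$
\int_0^T|\zeta'|^2dt\geq\Big(\frac{\pi-\theta}{T}\Big)^2\int_0^T|\zeta|^2dt .
$$
So \eqref{index} is positive for every $b\neq0$, and $m(x)>0$ by (i).
\end{proof}

\begin{proof}[Proof of \thm{T:crit}]
By (a) and parts (i), (ii) of \lem{L:point}, the continuous function $m$
has no zeros. By (b) and part (iii), it is positive somewhere. Since $\Db$
is connected and compact, $m\geq m_0>0$ on $\Db$. For $b\in L^2(0,T;X)$
the projection $\bP$ drops out of the quadratic form, and
$$
\langle(\bH+\bJ\bK)b,b\rangle
=\int_D\langle\bQ_xb(\cdot,x),b(\cdot,x)\rangle\,dx\geq m_0\|b\|^2 .
$$
Now \lem{L:zone} shows that $\bG_t$ is bounded on $\R$.

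If \eqref{press} holds throughout $\Db$, then $m>0$ everywhere by (iii),
and (a) follows from (ii).
\end{proof}

\section{Construction of stable flows}\label{S:constr}

All flows in this section have the form
$\chi_t=\Phi\circ R_t\circ\Phi^{-1}$, where the diffeomorphism $\Phi$
commutes with $R_{2\pi/N}$. Then $\chi_{2\pi/N}=R_{2\pi/N}$. So
\eqref{iso} holds with $T=\theta=2\pi/N$, and \eqref{press} becomes
\begin{equation}\label{pressN}
\n^2p<\nu^2I,\qquad \nu=\frac N2-1 .
\end{equation}
For the rigid rotation $e\times x$ the eigenvalues of $\n^2p$ are $1,1,0$.
If $N\geq5$, then $\nu^2\geq9/4$, so \eqref{pressN} holds for all steady
flows that are $C^2$-close to this rotation. To prove \thm{T:main} we need
to find $\Phi$ for which $\chi_t$ is an Euler flow in the given domain.

Let $\p_\theta=(e\times x)\cdot\n$ act on Cartesian components. The
rotations act on functions and on vector fields in $D_0$, with generator
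$$
\bL h=\p_\theta h,\qquad \bL\zeta=\p_\theta\zeta-e\times\zeta,
$$
respectively. We use rotation invariant Sobolev norms, so that the
\emph{modes} $\Ker(\bL-ij)$, $j\in\Z$, are mutually orthogonal. Let
$H^s_N$ denote the functions or fields of class $H^s$ that are invariant
under $R_{2\pi/N}$. They contain only the modes $j\in N\Z$. Let $\Pi$ be
the projection that removes the mode $j=0$. The operators $\bP$ and
$e\times$ commute with rotations, and $\bL^{-1}$ is bounded on
$\Pi H^s_N$.

\begin{lemma}\label{L:lin}
For integers $s\geq2$ and $N\geq3$, the map
$$
\eta\mapsto\big(\bP(\eta+2e\times\bL^{-1}\eta),\ \dv\eta,\
n\cdot\eta|_{\p D_0}\big)
$$
is an isomorphism of $\Pi H^s_N(D_0;\R^3)$ onto
$$
\bP\Pi H^s_N(D_0;\R^3)\times\Pi H_N^{s-1}(D_0)\times\Pi H_N^{s-1/2}(\p D_0).
$$
\end{lemma}

\begin{proof}
On the mode $j$ we have $\eta+2e\times\bL^{-1}\eta=E_j\eta$, where
$$
E_j\eta=\eta+\frac{2}{ij}\,e\times\eta .
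$$
The constant matrix $E_j$ is Hermitian and commutes with every $R_\theta$.
Its eigenvalues $1$ and $1\pm2/j$ lie in $[1/3,5/3]$, since $|j|\geq3$.

Let $(W,h_1,h_2)$ be data in the mode $j$. The first equation means that
$\eta=E_j^{-1}(W+\n q)$ for some $q$. The other two become
$$
\dv\big(E_j^{-1}(W+\n q)\big)=h_1\ \text{ in }D_0,\qquad
n\cdot E_j^{-1}(W+\n q)=h_2\ \text{ on }\p D_0 .
$$
This is the Neumann problem for a coercive Hermitian form. Its
compatibility condition holds, since $h_1$ and $h_2$ have zero integrals
for $j\neq0$. So $\n q$ exists and is unique. By uniqueness it belongs to
the mode $j$. Elliptic regularity gives
$$
\|\eta\|_{H^s}\leq C\big(\|W\|_{H^s}+\|h_1\|_{H^{s-1}}
+\|h_2\|_{H^{s-1/2}}\big).
$$
The constant is independent of $j$, because the matrices $E_j$ are
uniformly bounded and uniformly positive. It remains to square and sum
over $j$.
\end{proof}

\begin{proof}[Proof of \thm{T:main}]
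Let $s=k+2$, so that $H^s\subset C^k$ and $H^{s-1}$ is an algebra. Our
unknowns are a field $\eta\in\Pi H^s_N(D_0;\R^3)$ and a rotation invariant
function $h\in H^{s-1/2}(\p D_0)$. Let $\tilde h$ be the harmonic
extension of $h$, and put
$$
\zeta=\bL^{-1}\eta+\tilde h\,\n f_0,\qquad \Phi(x)=x+\zeta(x).
$$
Then $\Phi$ commutes with $R_{2\pi/N}$, and $\bL\zeta=\eta$. In
particular, $\p_\theta\zeta=\eta+e\times\zeta$ lies in $H^s$, just as
$\zeta$ does. We will solve the system
\begin{align}
\bP\Pi\big(\eta+2e\times\zeta+\p\zeta^\top\p_\theta\zeta\big)&=0
&&\text{in }D_0,\label{s1}\\
\p_\theta\det\p\Phi&=0&&\text{in }D_0,\label{s2}\\
\p_\theta(f\circ\Phi)&=0&&\text{on }\p D_0,\label{s3}\\
(\bI-\Pi)(f\circ\Phi)&=0&&\text{on }\p D_0.\label{s4}
\end{align}

Let us check that no derivatives are lost. For $\zeta,w\in H^s$ we have
$$
\curl(\p\zeta^\top w)=\sum_l\n w_l\times\n\zeta_l\in H^{s-1}.
$$
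By the standard estimate
$\|\bP W\|_{H^s}\leq C(\|\curl W\|_{H^{s-1}}+\|W\|_{L^2})$, the bilinear
map $(\zeta,w)\mapsto\bP(\p\zeta^\top w)$ is bounded from $H^s\times H^s$
to $H^s$. Next, the map $R_{-t}\circ\Phi\circ R_t$ has Jacobian
$(\det\p\Phi)\circ R_t$, and its derivative at $t=0$ is $\eta$. Hence
$$
\p_\theta\det\p\Phi=\cof(\p\Phi):\p\eta\in H^{s-1}.
$$
Finally,
$$
\p_\theta(f\circ\Phi)=\n f(\Phi)\cdot(e\times\Phi+\eta)\in H^s .
$$
Thus the left sides of \eqref{s1}--\eqref{s3} lie in the three spaces of
\lem{L:lin}, and that of \eqref{s4} lies in the same space as $h$.
Together they form a $C^1$ function of $(\eta,h)$ and of the
$R_{2\pi/N}$-invariant parameter $f\in C^{s+3}$.

This function vanishes at $\eta=0$, $h=0$, $f=f_0$. Since
$\n f_0(x)\cdot(e\times x)\equiv0$ and $\n f_0=n$ on $\p D_0$, its
derivative in $(\eta,h)$ at that point is
$$
(\eta,h)\mapsto\big(\bP(\eta+2e\times\bL^{-1}\eta),\ \dv\eta,\
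n\cdot\eta,\ h\big).
$$
By \lem{L:lin} and the implicit function theorem, the system has a
solution for all $f$ near $f_0$, and this solution tends to zero as
$f\to f_0$.

For small $\varepsilon$ the map $\Phi$ is a $C^k$ embedding close to the
identity. By \eqref{s3} and \eqref{s4}, it sends each component of
$\p D_0$ into, and hence onto, the neighboring component of $\{f=0\}$. So
$\Phi(\Db_0)=\Db$. The flow $\chi_t=\Phi\circ R_t\circ\Phi^{-1}$ of $\Db$
is generated by
$$
u(x)=(\p_\theta\Phi)(\Phi^{-1}(x))=e\times x+\eta(\Phi^{-1}(x)).
$$
This field is of class $C^k$ and is tangent to $\p D$. By \eqref{s2}, it
is divergence-free.

To verify the Euler equation, consider the $1$-form
$\alpha=\sum_l\p_\theta\Phi_l\,d\Phi_l$. It corresponds to the vector
field
$$
\p\Phi^\top\p_\theta\Phi=e\times x+\n\big(\zeta\cdot(e\times x)\big)
+\eta+2e\times\zeta+\p\zeta^\top\p_\theta\zeta .
$$
By \eqref{s1}, $\alpha$ is the sum of a rotation invariant form and an
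exact form. So its Lie derivative along $e\times x$, which is
$$
\sum_l\p_\theta^2\Phi_l\,d\Phi_l+\tfrac12\,d|\p_\theta\Phi|^2,
$$
is exact. Since $\p_\theta^2\Phi=((u\cdot\n)u)\circ\Phi$, it follows that
$(u\cdot\n)u$ is a gradient.

Thus $u$ is a steady flow that is $C^2$-close to $e\times x$. It satisfies
\eqref{pressN} on $\Db$, and \thm{T:crit} applies. If $u$ is rigid, then
the bounded domain $D$ is invariant under a nontrivial one-parameter group
of motions, so it is a body of revolution.
\end{proof}

\begin{proof}[Proof of \thm{T:hypo}]
The map $\Phi-\mathrm{id}$ has Lipschitz constant $\kappa<1$ on the unit
disk, so $\Phi$ is an embedding. It commutes with $R_{2\pi/N}$, and the
trajectories of $u$ are $\Phi(e^{it}w)$. Let $J$ be multiplication by $i$.
Let us write the real-linear map $z\mapsto\kappa\bar w^{N-2}\bar z$ as
$r\sigma$, where $r=\kappa|w|^{N-2}$ and $\sigma$ is an orthogonal
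reflection. Then $\p\Phi=I+r\sigma$, and
$$
\p u=J\Lambda,\qquad \Lambda=(I-(N-1)r\sigma)(I+r\sigma)^{-1}.
$$
Since $\Lambda$ is symmetric, $\dv u=0$. Since $\Lambda$ is not scalar for
$r>0$, the field is not rigid. The acceleration at $\Phi(w)$ is
$-(w+(N-1)\kappa\bar w^{N-1})$. Its Jacobi matrix is symmetric, so it has
the form $-\n p$, where
$$
\n^2p=(I+(N-1)^2r\sigma)(I+r\sigma)^{-1}
$$
in the horizontal plane. The largest eigenvalue of $\n^2p$ is
$(1+(N-1)^2r)/(1+r)$. It is less than $\nu^2$ if and only if
$N(3N-4)r<N(N-4)$, that is, $r<\kappa_N$. As $r\leq\kappa$, part (i)
follows from \thm{T:crit}.

To prove (ii) we take $\xi=e$ in \eqref{BAS}. Then $\xi$ is constant, and
the horizontal vector $b$ satisfies $b'=-J\Lambda(t)b$. Along a trajectory
$r$ is constant and $\bar w^{N-2}$ is multiplied by $e^{-2i\nu t}$. Hence
$\Lambda(t)=e^{-\nu tJ}\Lambda(0)e^{\nu tJ}$, and $c=e^{\nu tJ}b$ solves
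$$
c'=-J(\Lambda(0)-\nu)c .
$$
The eigenvalues of $\Lambda(0)$ are $(1\mp(N-1)r)/(1\pm r)$. So the
exponents $\pm\mu$ of this system are given by
$$
\mu^2=-\det(\Lambda(0)-\nu)=\frac{(3N-4)^2r^2-(N-4)^2}{4(1-r^2)} .
$$
It remains to apply \eqref{WKB} and let $r\to\kappa$.
\end{proof}

\section{Necessary conditions}\label{S:nec}

Let us first derive \eqref{stretch}. Let $b_1,b_2$ solve \eqref{BAS} with
the same $\xi$. Since $b_1\times b_2$ is parallel to $\xi$, we have
$\det(b_1,b_2,\p u^\top\xi)=\det(b_1,b_2,\p u\,\xi)$. Therefore
$$
\det(b_1,b_2,\xi)'=-(\dv u)\det(b_1,b_2,\xi)=0 .
$$
Taking $b_1(0),b_2(0)$ orthonormal and using \eqref{WKB}, we get
$|\xi(0)|\leq\|\bG_t\|^2|\xi(t)|$. Here $\xi(0)=\p\chi_t^\top\xi(t)$, and
$\xi(t)$ is arbitrary. This gives \eqref{stretch}.

The proof of \thm{T:nec} uses two facts about transformation groups. A
locally compact group acting faithfully on a connected three-manifold is a
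Lie group (Pardon \cite{Pa}). A homeomorphism of finite order of a
connected manifold is the identity if it fixes a nonempty open set
pointwise (Newman \cite{Ne}).

\begin{proof}[Proof of \thm{T:nec}]
By \eqref{stretch}, $\p\chi_t$ is bounded for $t\geq0$. As its determinant
is one, it is bounded for $t\leq0$ as well. By the Arzel\`a--Ascoli
theorem, the closure $\Gamma$ of $\{\chi_t\}$ in the homeomorphism group
of $\Db$ is a compact connected abelian group. By Pardon's theorem it is a
torus.

Let $\Sigma$ be a component of $\p D$ that is not a torus. Suppose that
$\psi\in\Gamma$ has finite order and fixes a nonempty open subset of
$\Sigma$ pointwise. We attach the collar $\Sigma\times[0,1)$ to
$D\cup\Sigma$, and extend $\psi$ to it as $\psi|_\Sigma\times\mathrm{id}$.
Newman's theorem then shows that $\psi$ is the identity.

There are only countably many elements of finite order in $\Gamma$. So, by
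Baire's theorem, some point of $\Sigma$ is fixed by none of the nontrivial
ones. Its stabilizer is a closed torsion-free subgroup of a torus, and is
therefore trivial. Thus $\Gamma$ embeds in $\Sigma$. By invariance of
domain, $\dim\Gamma\leq2$, and equality would make $\Sigma$ a torus. Hence
$\Gamma$ is a circle or a point, and the homomorphism $t\mapsto\chi_t$ has
a nontrivial kernel.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:planar}]
The planar matrix $\p u(0)$ is traceless and commutes with $R_{2\pi/N}$.
So $\p u(0)=J$ by our normalization. The stream function is invariant
under $R_{2\pi/N}$, and its only critical point is a nondegenerate
extremum. Hence each of its other level sets is a single closed
streamline, invariant under $R_{2\pi/N}$. Let $P(x)$ be the period of the
streamline through $x$. Differentiating $\chi_{jP(x)}(x)=x$, we get
$$
\p\chi_t(x)|_{t=jP(x)}=I-j\,u(x)\otimes\n P(x).
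$$
If $P$ is not constant, then $\bG_t$ is unbounded by \eqref{stretch}.

Suppose that $P$ is constant. Linearization at the origin gives $P=2\pi$.
For $x\neq0$ we can write $R_{2\pi/N}x=\chi_{\tau(x)}(x)$, where
$\tau(x)\in\R/2\pi\Z$ is continuous. The rotation commutes with the flow,
so $N\tau=0$, and $\tau$ is constant. Linearizing at the origin again, we
find $\tau=2\pi/N$. Thus \eqref{iso} holds with $T=\theta=2\pi/N$.

On the axis, $\n^2p=-(\p u)^2$ has eigenvalues $1,1,0$, which gives
condition (b) of \thm{T:crit}. The matrix $R^{-1}\bA_T(x)$ fixes $e$, and
its horizontal block has determinant one. So $x$ is an alternating \Mane\
point if and only if $\Delta(x)=-2$. If $\min\Delta>-2$, then \thm{T:crit}
applies. If $\min\Delta<-2$, then at some interior point this block has an
eigenvalue less than $-1$. Since $\bB_t(x,e)$ is the horizontal block of
$\bA_t(x)$, exponential growth follows from \eqref{iter} and \eqref{WKB}.
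\end{proof}

\section{Lifespan of nearby solutions}\label{S:life}

In this section $u$ and $s$ are as in \thm{T:life}. We first pass from the
energy bound to higher norms.

\begin{lemma}\label{L:poly}
There are constants $C$ and $\ell$ such that every solution of
\eqref{lagr} with $b(0)\in H^s\cap X$ satisfies
$$
\|b(t)\|_{H^s}\leq C(1+t)^\ell\|b(0)\|_{H^s},\qquad t\geq0 .
$$
\end{lemma}

\begin{proof}
By regularity for the Neumann problem, the operators $\bH$, $\bH'$,
$\bH^{-1}$ and $\bJ$ are bounded on $H^s\cap X$. So $b$ and $b'$ remain in
$H^s$. Let us call a function \emph{tempered} if its $L^2$ norm is at most
a polynomial in $t$, independent of the solution, times
$\|b(0)\|_{H^s}$. We show by induction on $k\leq s$ that all spatial
derivatives of order $k$ of $b$ and $b'$ are tempered. For $k=0$ this
follows from \thm{T:crit} and the equation.

Let $k\geq1$. If $Y$ is a smooth field tangent to $\p D$, then the
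operator
$$
\bL_Yb=[Y,b]+(\dv Y)b
$$
maps $H^1\cap X$ into $X$. Let us view \eqref{lagr} as an identity between
$1$-forms, and take its Lie derivatives along $k$ such fields. Lie
derivatives preserve exact forms. So $\beta=\bL_{Y_1}\cdots\bL_{Y_k}b$
satisfies
$$
(\bH\beta)'+\bJ\beta=\bP W,
$$
where $W$ is a linear combination of derivatives of $b$ and $b'$ of order
less than $k$. Its coefficients are bounded, by periodicity, and so $W$ is
tempered. By \lem{L:zone} and Duhamel's formula $\beta$ is tempered, and
by the equation so is $\beta'$. This covers all derivatives of order $k$
away from the boundary, and the tangential ones near it.

Near the boundary we use local coordinates $(x^1,x^2,x^3)$ in which
$\p D=\{x^3=0\}$. We argue by a second induction, on the number of factors
$\p_3$ in a derivative $\p^\alpha\p_3$ of order $k$. The condition
$\dv b=0$ expresses $\p^\alpha\p_3b^3$, and its time derivative, through
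terms already known to be tempered.

For the other two components put $\beta^l=\p^\alpha\p_3b^l$, $l=1,2$. We
take the $dx^3\wedge dx^i$ component of the exterior derivative of
\eqref{lagr}, and apply $\p^\alpha$. The pressure disappears, and we
obtain
$$
\sum_{l=1}^2\big((g_{il}\beta^l)'+\Omega_{il}\beta^l\big)=W_i,\qquad i=1,2 .
$$
The right side involves only $\p^\alpha\p_3b^3$, $\p^\alpha\p_ib$,
derivatives of $b$ of lower order, and the time derivatives of these. So
it is tempered. For each fixed $x$ the homogeneous system is \eqref{can}
in the plane spanned by $\p_1$ and $\p_2$, with $\bH$ and $\bJ$ the
compressions of $g$ and $\Omega$ to that plane. The corresponding operator
$\bQ$ is a compression of $\bQ_x\geq m_0$. By \lem{L:zone}, the
fundamental matrix is bounded uniformly in time and in $x$. Duhamel's
formula shows that $\beta$ and $\beta'$ are tempered, which completes both
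inductions.
\end{proof}

\begin{proof}[Proof of \thm{T:life}]
By the theorem of Ebin and Marsden \cite{EM}, for $s>5/2$ the volume
preserving $H^s$ diffeomorphisms of $\Db$ form a Hilbert manifold, and the
Euler equation for the flow map $\varphi$ is a smooth ordinary
differential equation for the pair $(\varphi,\varphi')$. This equation is
invariant under composition on the left with the Euclidean motion
$\chi_T$. Hence the map
$$
\mathcal P:(\varphi(0),\varphi'(0))\mapsto
(\chi_T^{-1}\circ\varphi(T),\,R^{-1}\varphi'(T))
$$
is smooth near its fixed point $(\mathrm{id},u)$, and its iterates give
the solution at the times $jT$, up to a motion.

Let $\zeta$ be a variation of the solution $\varphi=\chi_t$, and $v$ the
corresponding variation of the velocity. From $\varphi'=U\circ\varphi$ we
get $\zeta'=v\circ\chi_t+\p u\,\zeta$. So $y=F^{-1}\zeta$ satisfies
$y'=b$, where $b$ solves \eqref{lagr} with
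$b(0)=\zeta'(0)-\p u\,\zeta(0)\in H^s$. It follows that the $j$-th power
of the differential $d\mathcal P$ at the fixed point is
$$
(\zeta(0),\zeta'(0))\mapsto\big(y(jT),\ b(jT)+\p u\,y(jT)\big).
$$
By \lem{L:poly}, $\|(d\mathcal P)^j\|\leq C(1+j)^a$ with $a=\ell+1$.

Let $z_j$ be the orbit of $(\mathrm{id},U_0)$ in a chart centered at the
fixed point. Then $\|z_0\|\leq C\delta$, and
$z_{j+1}=d\mathcal P\,z_j+O(\|z_j\|^2)$. Consequently,
$$
\|z_j\|\leq C_1(1+j)^a\Big(\delta+\sum_{l<j}\|z_l\|^2\Big).
$$
By induction, $\|z_j\|\leq2C_1(1+j)^a\delta$ as long as
$4C_1^2(1+j)^{2a+1}\delta\leq1$. Let us take $\gamma=1/(2a+2)$. For small
$\delta$ this range contains all $j$ with $jT\leq\delta^{-\gamma}$, and
for these $j$ we have $\|z_j\|\leq C\delta^{1-a\gamma}$.

Finally, $U-u=(\varphi'-u\circ\varphi)\circ\varphi^{-1}$. By smooth
dependence on the data over one period,
$\|U(t)-u\|_{H^s}\leq C\|z_j\|$ for $jT\leq t\leq(j+1)T$. Since
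$1-a\gamma>1/2$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} A.~A. Abrashkin and E.~I. Yakubovich, \emph{Planar rotational
flows of an ideal fluid}, Soviet Phys. Dokl. \textbf{29} (1984).

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, and M.~P. Coiculescu,
\emph{Finite-time singularity formation for the three-dimensional Euler
equations}, arXiv:2611.26772.

\bibitem{AK} V.~I. Arnold and B.~A. Khesin, \emph{Topological methods in
hydrodynamics}, Springer, 1998.

\bibitem{Br} Y.~Brenier, \emph{The least action principle and the related
concept of generalized flows for incompressible perfect fluids}, J. Amer.
Math. Soc. \textbf{2} (1989).

\bibitem{Dai} M.~Dai, \emph{Floquet instability near a stationary Euler
flow in 3D}, arXiv:2609.30401.

\bibitem{DK} Ju.~L. Daleckii and M.~G. Krein, \emph{Stability of solutions
of differential equations in Banach space}, Amer. Math. Soc., 1974.

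\bibitem{DE} T.~D. Drivas and T.~M. Elgindi, \emph{Singularity formation
in the incompressible Euler equation in finite and infinite time}, EMS
Surv. Math. Sci. \textbf{10} (2023).

\bibitem{EM} D.~G. Ebin and J.~Marsden, \emph{Groups of diffeomorphisms
and the motion of an incompressible fluid}, Ann. of Math. \textbf{92}
(1970).

\bibitem{EMP} D.~G. Ebin, G.~Misio{\l}ek, and S.~C. Preston,
\emph{Singularities of the exponential map on the volume-preserving
diffeomorphism group}, Geom. Funct. Anal. \textbf{16} (2006).

\bibitem{FS} S.~Friedlander and A.~Shnirelman, \emph{Instability of steady
flows of an ideal incompressible fluid}, in: Mathematical fluid mechanics,
Birkh\"auser, 2001.

\bibitem{FV} S.~Friedlander and M.~M. Vishik, \emph{Instability criteria
for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett.
\textbf{66} (1991).

\bibitem{FY} S.~Friedlander and V.~Yudovich, \emph{Instabilities in fluid
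motion}, Notices Amer. Math. Soc. \textbf{46} (1999).

\bibitem{GS1} Th.~Gallay and D.~Smets, \emph{On the linear stability of
vortex columns in the energy space}, J. Math. Fluid Mech. \textbf{21}
(2019).

\bibitem{GS2} Th.~Gallay and D.~Smets, \emph{Spectral stability of
inviscid columnar vortices}, Anal. PDE \textbf{13} (2020).

\bibitem{GL} D.~Guimbard and S.~Leblanc, \emph{Local stability of the
Abrashkin--Yakubovich family of vortices}, J. Fluid Mech. \textbf{567}
(2006).

\bibitem{Ko} H.~Koch, \emph{Transport and instability for perfect fluids},
Math. Ann. \textbf{323} (2002).

\bibitem{Le} S.~Leblanc, \emph{Local stability of Gerstner's waves},
J. Fluid Mech. \textbf{506} (2004).

\bibitem{LDE} S.~Le Diz\`es and C.~Eloy, \emph{Short-wavelength
instability of a vortex in a multipolar strain field}, Phys. Fluids
\textbf{11} (1999).

\bibitem{LH} A.~Lifschitz and E.~Hameiri, \emph{Local stability conditions
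in fluid dynamics}, Phys. Fluids A \textbf{3} (1991).

\bibitem{Lo} D.~Lortz, \emph{\"Uber die Existenz toroidaler
magnetohydrostatischer Gleichgewichte ohne Rotationstransformation},
Z. Angew. Math. Phys. \textbf{21} (1970).

\bibitem{Ne} M.~H.~A. Newman, \emph{A theorem on periodic transformations
of spaces}, Quart. J. Math. \textbf{2} (1931).

\bibitem{Pa} J.~Pardon, \emph{The Hilbert--Smith conjecture for
three-manifolds}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem{Ro} P.~Rouchon, \emph{On the Arnol'd stability criterion for
steady-state flows of an ideal fluid}, European J. Mech. B Fluids
\textbf{10} (1991).

\bibitem{SV} L.~Sadun and M.~Vishik, \emph{The spectrum of the second
variation of the energy for an ideal incompressible fluid}, Phys. Lett. A
\textbf{182} (1993).

\bibitem{Sh} R.~Shvydkoy, \emph{Cocycles and Ma\~{n}e sequences with an
application to ideal fluids}, J. Differential Equations \textbf{229}
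(2006).

\bibitem{Yu} V.~I. Yudovich, \emph{Eleven great problems of mathematical
hydrodynamics}, Mosc. Math. J. \textbf{3} (2003).

\bibitem{Zh} F.~Zheng, \emph{Finite-time blowup of the Euler equation
without forcing}, arXiv:2610.02509.

\end{thebibliography}

\end{document}
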